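\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\A}{\mathbb A}
\newcommand{\Afill}{\mathbb A_{\mathrm{fill}}}
\newcommand{\HH}{\mathbb H}
\newcommand{\C}{\mathcal C}
\newcommand{\Hs}{\mathcal H}
\newcommand{\Ns}{\mathcal N}
\newcommand{\T}{\mathcal T}
\newcommand{\FS}{\mathcal{FS}}
\newcommand{\FF}{\mathcal F}
\newcommand{\CS}{\mathcal{CS}}

\title{Universal Cannon--Thurston maps: the optimal domain for surface groups, and the case of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The universal Cannon--Thurston map of Leininger, Mj and Schleimer is defined at the filling points of the circle at infinity of a closed surface group. Replacing the curve complex by a larger hyperbolic graph, we extend it to a maximal domain, whose complement has Hausdorff dimension zero. For each free group of rank at least three, the same method gives a hyperbolic graph with a cobounded action of the automorphism group, and a universal Cannon--Thurston map onto its boundary. This map identifies exactly the endpoints of leaves dual to free arational trees.
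\end{abstract}

\tableofcontents

\section{Introduction.}

\subsection{Statement of results.}

Let $S$ be a closed oriented hyperbolic surface with universal cover $\HH$ and a marked point $z$. Point pushing makes $\pi_1(S)$ a normal subgroup of $\Mod(S,z)$, which acts both on $\partial\HH$ and on the curve complex $\C(S,z)$. Call two distinct points of $\partial\HH$ \emph{paired} if they are the endpoints of a leaf, or vertices of a complementary polygon, of a lifted ending lamination. Let $\Afill$ be the set of $x\in\partial\HH$ such that every ray to $x$ crosses a lift of every simple closed geodesic. Leininger, Mj and Schleimer \cite{LMS} proved that an orbit map $\pi_1(S)\to\C(S,z)$ extends continuously to $\Afill$. The extension is a quotient map onto $\partial\C(S,z)$, and it identifies exactly the paired points.

As they remark, some points have to be discarded, since the quotient of the whole circle is not Hausdorff. But $\Afill$ omits the limit sets of all proper subsurface groups, a set of positive Hausdorff dimension. Our first theorem says how little must be discarded. Call a geodesic of $\HH$ \emph{simple} if it crosses none of its $\pi_1(S)$--translates. Let $Z$ be the set of endpoints of simple geodesics that are not endpoints of leaves of lifted ending laminations, and put $\A(S)=\partial\HH-Z$.

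\begin{theorem}[Optimal domain]\label{T:surface}
There is a hyperbolic graph $X$ with a cobounded action of $\Mod(S,z)$ and an equivariant coarsely Lipschitz map to $\C(S,z)$, such that an orbit map $\Phi:\pi_1(S)\to X$ extends continuously to $\A(S)$. The extension
\[\partial\Phi:\A(S)\to\partial X\]
is closed, surjective and $\Mod(S,z)$--equivariant, and it identifies exactly the paired points. For no strictly larger subset of $\partial\HH$ is the identification of paired points a closed map onto a Hausdorff space.
\end{theorem}

By Birman and Series \cite{BS}, $Z$ has Hausdorff dimension zero. Since $\Afill\subset\A(S)$ is a union of fibers, $\partial\Phi$ restricts to a quotient map on it. Thus $\partial\C(S,z)$ embeds equivariantly in $\partial X$, and $\partial\Phi$ extends the map of \cite{LMS}.

The construction does not need a surface. Let $F$ be a free group of rank $N\ge3$. Here the role of ending laminations is played by the dual laminations $L(T)$ of free arational trees. Fix a Cayley tree of $F$. A segment $J$ in it \emph{sees} an edge $e$ of a free splitting $T$ if every line through $J$ crosses $e$ when realized in $T$. We call $x\in\partial F$ \emph{non-filling} if there are a ray to $x$ and one-edge free splittings $T_n$ such that
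\begin{itemize}
\item the initial segment of length $n$ of the ray sees no edge of $T_n$, and
\item $T_n$ converges in compactified Outer space to a tree that is not free arational.
\end{itemize}
Let $\A(F)$ be the set of the remaining, \emph{filling}, points.

\begin{theorem}[Universal Cannon--Thurston map for free groups]\label{T:free}
There is a hyperbolic graph $X$ with a cobounded action of $\Aut(F)$ such that an orbit map $\Phi:F\to X$ of the inner automorphisms extends continuously to $\A(F)$, and to no other point of $\partial F$. The extension
\[\partial\Phi:\A(F)\to\partial X\]
is closed, surjective and $\Aut(F)$--equivariant. Distinct points $x,y$ have the same image if and only if $(x,y)\in L(T)$ for a free arational tree $T$. The set $\A(F)$ contains the endpoints of all such leaves, and every infinite word in which all reduced words occur.
\end{theorem}

In particular $\A(F)$ is residual and has full uniform measure.

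Cannon--Thurston maps go back to \cite{CT}, and Mitra \cite{Mit} constructed them for all hyperbolic extensions with hyperbolic kernel. G\"ultepe, Leininger and Pho-On \cite{GLP} carried \cite{LMS} over to punctured surfaces, again with a domain of filling points. When the kernel is free there, only automorphisms induced by homeomorphisms of one surface act. Dowdall, Kapovich and Taylor \cite{DKT} treated extensions of $F$ by convex cocompact, purely atoroidal subgroups of $\Out(F)$. They showed that the Cannon--Thurston map of such an extension identifies only endpoints of leaves dual to free arational trees. For degenerate Kleinian closed surface groups without parabolics, only paired points are identified \cite{Mj}. Our maps are universal for these families.

\begin{corollary}
Let $f$ be one of the Cannon--Thurston maps from \cite{Mj} or \cite{DKT} just described, and let $\A$ be $\A(S)$ or $\A(F)$ accordingly. Then $\partial\Phi=\phi\circ f|_{\A}$ for a continuous map $\phi:f(\A)\to\partial X$.
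\end{corollary}

Indeed, $f$ is closed and $\A$ is a union of its fibers, so $f|_\A$ is a quotient map onto its image.

For free groups the first difficulty is to find a target. The obvious analogues of $\C(S,z)$ are not hyperbolic \cite{BB,HH}. Genevois and Horbez \cite{GH} proved that $\Aut(F)$ is acylindrically hyperbolic, and Handel and Mosher \cite[Question 5]{HM26} ask for a natural and useful hyperbolic space on which it acts. The boundary of our graph is, by Theorem \ref{T:free}, a canonical quotient of a subset of $\partial F$.

Both theorems come from one result about hyperbolic groups, Theorem \ref{T:general}. Its main hypothesis is a version of the flaring condition of Bestvina--Feighn \cite{BF92} and Mj--Sardar \cite{MS}, for a bundle whose fibers need not be properly embedded. Sections given by triples of boundary points are due to Mosher \cite{Mos}. Our retractions imitate Mitra's ladders \cite{Mit}, and the use of convex half-spaces comes from \cite{LMS}. Flaring for free groups rests on the analysis of folding paths by Bestvina and Feighn \cite{BF14}.

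We verify the hypotheses of Theorem \ref{T:general} only for closed surface groups and free groups. For free groups we do not prove that the domain is maximal among all possible targets. Nor do we decide whether the candidate complex proposed in \cite{HM26} is hyperbolic.

\subsection{Notation and conventions.}

\subsubsection{Hyperbolic graphs.}
Graphs are connected, with edges of length one. They need not be locally finite. We write $(x\cdot y)_w$ for the Gromov product, and $\delta$--hyperbolicity refers to the four-point inequality. In a hyperbolic graph, a path of length $n$ from $x$ to $y$ passes within $(x\cdot y)_w+O(\log n)$ of $w$. We use two criteria.

First, a graph is hyperbolic if its $18$--bilipschitz embedded cycles have bounded length \cite[Proposition 5.1]{HuM}. Second, suppose $Y'$ is obtained from a hyperbolic graph $Y$ by adding edges, and that $Y$--geodesics joining the ends of new edges have uniformly bounded diameter in $Y'$. Then $Y'$ is hyperbolic, and $Y$--geodesics are uniformly Hausdorff close in $Y'$ to $Y'$--geodesics \cite[Proposition 2.5]{KR}.

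\subsubsection{Curve complexes.}
Curve complexes are hyperbolic \cite{MM}, and mapping class groups act on them acylindrically \cite{Bow}. The boundary of $\C(S)$ is the space of ending laminations. If curves $v_n$ converge to $\lambda\in\partial\C(S)$, then every Hausdorff limit of the $v_n$ contains $\lambda$ \cite{Kla}. For standard facts on geodesic laminations see \cite{CB}.

For a multicurve $w$, let $T_w$ be the dual tree. The fiber of $\C(S,z)\to\C(S)$ over a vertex $v$ is $T_v$. The preimage of an edge $[v,v']$ is the quotient of $[v,v']\times T_{v\cup v'}$ by the collapse maps at the two ends; see \cite{KLS} and \cite[\S2.3]{LMS}.

\subsubsection{Outer space.}\label{S:outer}
Points $G$ of Outer space are graphs of volume one, with universal covers $\widetilde G$. We write $\ell_T(g)$ for translation length. A free splitting has at most $3N-3$ orbits of natural edges. Let $\FS$ be the graph of free splittings, with an edge for each collapse. Let $\FF$ be the free factor graph. Let $\CS$ be the co-surface graph of \cite{DT}, whose vertices are the primitive conjugacy classes. There are coarsely Lipschitz projections from Outer space to $\FS$ to $\FF$ to $\CS$, and we use them to measure distances between graphs, splittings and factors. We need the following facts, in which all constants depend only on $N$ and on the named parameters.

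\begin{enumerate}
\item[(O1)] \cite[Propositions 2.2, 2.5 and Lemma 2.3]{BF14}. Given $G$ and $G'$, there is a greedy folding path $G_t$, parametrized by arclength, from a point in the closed simplex of $G$ to $G'$. Rescale the trees along it so that the folding maps are isometric on edges. Let $s<t$, and let $f$ be the map from $\widetilde G_s$ to the final tree. There is $h$ such that $p,q\in\widetilde G_s$ are identified in $\widetilde G_t$ exactly when $f(p)=f(q)$ and $f([p,q])$ lies in the closed $h$--ball about $f(p)$.

\item[(O2)] \cite{HM13,BFsub,BF14,KR,DT}. The graphs $\FS$, $\FF$ and $\CS$ are hyperbolic. Folding paths project to uniform reparametrized quasigeodesics in each. The maps $\FS\to\FF\to\CS$ send geodesics uniformly Hausdorff close to geodesics.

\item[(O3)] \cite[\S6]{BF14}. A segment of $\widetilde G_t$ is \emph{illegal} if it contains no legal segment of length $3$. There is $I>3$, and for each $D$ there is $C$, with the following property. Suppose that a proper free factor $A$ has $d_\FF(A,G_s)\le D$, and that $d_\FF(G_s,G_t)\ge C$. If $t>s$, the minimal $A$--subtree of $\widetilde G_t$ contains no illegal segment of length $I$. If $t<s$, it contains no legal segment of length $3$. (This restates the fact that the left and right projections of \cite{BF14} are coarse Lipschitz retractions onto the path.)

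\item[(O4)] \cite{BR,Ham,DT}. A sequence in Outer space converges to a point of $\partial\CS$ if and only if its accumulation points in the compactification are all free arational and have the same dual lamination. This identifies $\partial\CS$ with the set of such laminations. The same holds for sequences of free splittings, by perturbing them into Outer space.

\item[(O5)] Recall that $L(T)$ consists of the lines which, for every $\epsilon>0$, are limits of axes of elements with $\ell_T<\epsilon$. Translation length extends to a continuous pairing $\langle T,\mu\rangle$ of very small trees with currents. It vanishes exactly when $\mu$ is supported in $L(T)$ \cite{KL}. If $T$ is free arational, then $L(T)$ has a unique minimal sublamination $L_0(T)$. The ends of any other leaf are joined by a finite chain of leaves of $L_0(T)$ \cite{Rey,CHR}. If a nonzero current pairs to zero with such a $T$ and with a very small tree $T'$, then $T'$ is free arational and $L(T')=L(T)$ \cite[\S4]{BR}.

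\item[(O6)] For a basis $\{a_i\}$ put $V(T)=\inf_{P\in T}\sum_i d(P,a_iP)$. This function is upper semicontinuous in $T$. An equivariant map from a free simplicial tree to a very small tree, isometric or constant on edges, has backtracking at most the volume of the quotient graph \cite{GJLL}. If $T$ is free arational, there are bases for which $V(T)$ is arbitrarily small \cite[Proposition 2.2]{LL}.
\end{enumerate}

\section{Sections.}

In this section and the next, $\Gamma$ is a non-elementary hyperbolic group that is normal in a group $E$. Thus $E$ acts on $\partial\Gamma$, on which we fix a metric. We also fix a $\delta$--hyperbolic graph $B$ with a cobounded action of $E/\Gamma$.

\subsection{A median algebra.}

Three points of $\partial\Gamma$ have a center in every hyperbolic model of $\Gamma$ at once. We enlarge the set of triples so that it becomes closed under medians.

A \emph{section} $\sigma$ is a collection of subsets of $\partial\Gamma$, said to \emph{win} for $\sigma$, such that
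\begin{itemize}
\item exactly one of $U$ and $\partial\Gamma-U$ wins, and supersets of winning sets win;
\item whether $U$ wins depends only on its intersection with a fixed finite set;
\item no single point wins.
\end{itemize}
Any two winning sets meet. For distinct $x,y,w$, the section $\langle x,y,w\rangle$ consists of the sets containing at least two of these points. Let $\Sigma$ be the set of all sections.

The \emph{median} $m(\sigma,\tau,\rho)$ consists of the sets that win for at least two of $\sigma,\tau,\rho$. This makes $\Sigma$ a median algebra; see \cite{Rol} for background. The map $m(\sigma,\tau,\cdot)$ is a \emph{retraction} onto the interval $[\sigma,\tau]$, which consists of the sections for which every set winning for both $\sigma$ and $\tau$ wins. A set \emph{separates} two sections if it wins for just one of them. A \emph{rectangle} is a cyclic sequence $\sigma_1,\dots,\sigma_4$ with $\sigma_i\in[\sigma_{i-1},\sigma_{i+1}]$. Opposite sides of a rectangle are separated by the same sets.

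A section is \emph{$\epsilon$--spread} if no set of diameter less than $\epsilon$ wins for it. Every section is $\epsilon$--spread for some $\epsilon>0$. We write $\sigma_n\to x$ if each neighborhood of $x$ wins for all large $n$. By compactness, every sequence of sections has a subsequence that is uniformly spread or converges to a point.

\subsection{Flaring systems.}

Suppose that for each vertex $b\in B$ we have a reflexive symmetric relation $\sim_b$ on $\Sigma$, and that the family is $E$--invariant. Let $\Sigma_b$ be the graph defined by $\sim_b$. We call the family a \emph{flaring system} if the following hold.
\begin{enumerate}
\item[(S1)] Retractions preserve each $\sim_b$.
\item[(S2)] In every rectangle, $\sigma_1\sim_b\sigma_2$ or $\sigma_1\sim_b\sigma_4$.
\item[(S3)] For each $\epsilon$, the $\epsilon$--spread sections have finite diameter in $\Sigma_b$. The action of $\Gamma$ on $\Sigma_b$ is cobounded.
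\item[(S4)] There is an integer $R>2\delta$ as follows. Suppose that $(b'\cdot b'')_b\le2\delta$ and that $b',b''$ are at least $R$ from $b$. If $\sigma,\tau$ are within distance $2$ in both $\Sigma_{b'}$ and $\Sigma_{b''}$, then $\sigma\sim_b\tau$.
\end{enumerate}

The \emph{total graph} $X$ has vertices $(b,\sigma)$. A horizontal edge joins $(b,\sigma)$ to $(b',\sigma)$ when $b$ and $b'$ are adjacent. A vertical edge joins $(b,\sigma)$ to $(b,\tau)$ when $\sigma\sim_b\tau$. By (S3), $X$ is connected and $E$ acts on it coboundedly. The projection $X\to B$ is $1$--Lipschitz, so horizontal copies of geodesics are geodesics. By (S1), retractions induce $1$--Lipschitz maps of $X$. Using $m(\sigma,\rho,\cdot)$ we get
\begin{equation}\label{E:mono}
d\big((b,\sigma),(b,\rho)\big)\le d\big((b,\sigma),(b,\tau)\big)\qquad\text{for }\rho\in[\sigma,\tau].
\end{equation}

A \emph{chain over} $Y\subset B$ is a sequence of sections in which consecutive terms are related at some vertex of $Y$. A path in $X$ gives a chain over its projection.

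\begin{lemma}\label{L:refine}
Suppose $\sigma$ and $\tau$ are joined by a chain over $Y'$ and by a chain over $Y''$, each with at most $n$ steps. Then they are joined by a single chain with at most $n^2$ steps that is over $Y'$ and also over $Y''$.
\end{lemma}
\begin{proof}
Call a chain monotone if each set changes between winning and losing at most once along it. Given a chain $(\tau_i)$ from $\sigma$ to $\tau$, put $\lambda_0=\sigma$ and $\lambda_i=m(\lambda_{i-1},\tau_i,\tau)$. This sequence is monotone and ends at $\tau$. The retraction $m(\lambda_{i-1},\tau,\cdot)$ sends $(\tau_{i-1},\tau_i)$ to $(\lambda_{i-1},\lambda_i)$. So we may assume that both given chains are monotone.

Replace each step $(\lambda,\lambda')$ of the first chain by the image of the second chain under $m(\lambda,\lambda',\cdot)$. A new step $(\alpha,\beta)$ is a retracted step of the second chain. By monotonicity it is also the image of $(\lambda,\lambda')$ under $m(\alpha,\beta,\cdot)$. Now apply (S1).
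\end{proof}

Given a geodesic $[c_1,c_2]$ in $B$, let $t(b)=(b\cdot c_2)_{c_1}$. This function is $1$--Lipschitz and restricts to arclength on the geodesic. For a vertex $c\in[c_1,c_2]$, the triangle inequality gives $(b\cdot c_1)_c\ge t(c)-t(b)$ and $(b\cdot c_2)_c\ge t(b)-t(c)$. Since $(c_1\cdot c_2)_c=0$, hyperbolicity gives
\begin{equation}\label{E:sides}
t(b')+2\delta<t(c)<t(b'')-2\delta\quad\Longrightarrow\quad(b'\cdot b'')_c\le2\delta .
\end{equation}

\begin{lemma}\label{L:flare}
Put $s(n)=R(1+\lceil2\log_2n\rceil)$, and let $c$ be a vertex of $[c_1,c_2]$. Suppose $\sigma$ and $\tau$ are joined by chains with at most $n$ steps over both $\{t\le t(c)-s(n)\}$ and $\{t\ge t(c)+s(n)\}$. Then $\sigma\sim_c\tau$.
\end{lemma}
\begin{proof}
Take the chain from Lemma \ref{L:refine}. By \eqref{E:sides} and (S4), each of its steps is related at all vertices of $[c_1,c_2]$ within $s(n)-R$ of $c$. By (S4) again, we may merge the steps in pairs, at the cost of decreasing this radius by $R$. After $\lceil2\log_2n\rceil$ rounds one step remains.
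\end{proof}

\begin{lemma}\label{L:tree}
Let $c$ be a vertex of $B$, and let $\Sigma_0$ be the median algebra generated by $k$ sections. There is a median-preserving map $\sigma\mapsto\bar\sigma$ from $\Sigma_0$ onto the vertices of a finite tree $\T$ with the following properties.
\begin{enumerate}
\item Sections with the same image are within $2^k$ in $\Sigma_c$.
\item For each edge of $\T$ there are $\alpha\not\sim_c\beta$ such that $m(\alpha,\beta,\cdot)$ sends the elements of $\Sigma_0$ on one side of the edge to $\alpha$, and those on the other side to $\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
The algebra $\Sigma_0$ is the vertex set of a finite CAT(0) cube complex. A hyperplane is determined by how it partitions the generators, so there are at most $2^k$ of them. Edges dual to the same hyperplane are images of each other under retractions. So either all of them or none of them join sections related at $c$. Collapse the hyperplanes of the first kind. By (S2) no two of the remaining hyperplanes cross, and the quotient is a tree. For (2), let $\alpha,\beta$ be the ends of a dual edge.
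\end{proof}

\subsection{Hyperbolicity.}

\begin{lemma}\label{L:morse}
Given $\epsilon>0$, the following holds for all large $n$. If $\gamma$ is a path in $X$ of length at most $n$ from $(c_1,\rho)$ to $(c_2,\rho)$, and $c$ is a vertex of $[c_1,c_2]$, then $\gamma$ passes within $\epsilon n$ of $(c,\rho)$.
\end{lemma}
\begin{proof}
Suppose not, and put $r=\epsilon n$. Cut $\gamma$ into $k$ pieces of length at most $r/20$, with $k$ bounded in terms of $\epsilon$. Call a piece \emph{near} if its projection to $B$ comes within $r/10$ of $c$, and \emph{far} otherwise.

A far piece stays $r/20$ away from each vertex $c'\in[c_1,c_2]$ within $r/20$ of $c$. For large $n$ it therefore cannot contain points over $b'$ and $b''$ with $(b'\cdot b'')_{c'}\le2\delta$. By \eqref{E:sides}, if the range of $t$ on a far piece comes within $r/30$ of $t(c)$, then this range has length at most $4\delta+2$. Since $s(n)=O(\log n)$, we can choose a vertex $c^*\in[c_1,c_2]$ within $r/40$ of $c$ so that every far piece lies over $\{t\le t(c^*)-s(n)\}$ or over $\{t\ge t(c^*)+s(n)\}$. Call these pieces \emph{left} and \emph{right}. The first piece is left and the last is right. A left piece is never adjacent to a right piece.

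Apply Lemma \ref{L:tree} at $c^*$ to the sections at the cut points. Each piece determines a geodesic in $\T$, and these form a closed walk based at $\bar\rho$.

The geodesic of a near piece misses $\bar\rho$. To see this, let $\sigma,\sigma'$ be the sections at its ends, and write $d^*$ for the distance in $X$ between points over $c^*$. The piece projects to within $7r/40$ of $c^*$. Hence $d^*(\sigma,\sigma')\le0.4r$ and $d^*(\sigma,\rho)\ge0.8r$. If $\bar\rho\in[\bar\sigma,\bar\sigma']$, then $m(\sigma,\sigma',\rho)$ has image $\bar\rho$. Then \eqref{E:mono} gives $d^*(\sigma,\rho)\le0.4r+2^k$, which is false for large $n$.

So, among the pieces whose geodesics contain $\bar\rho$, some left piece is followed next by a right piece. They are not adjacent, and between them the walk stays in one component of $\T-\{\bar\rho\}$. Both pieces therefore cross the edge joining $\bar\rho$ to that component. Let $\alpha\not\sim_{c^*}\beta$ correspond to this edge. Retracting the two pieces by $m(\alpha,\beta,\cdot)$ gives two chains between $\alpha$ and $\beta$, and Lemma \ref{L:flare} gives $\alpha\sim_{c^*}\beta$. This is a contradiction.
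\end{proof}

\begin{theorem}\label{T:hyp}
The total graph of a flaring system is hyperbolic.
\end{theorem}
\begin{proof}
Let $\gamma$ be an $18$--bilipschitz embedded cycle of very large length $n$, and put $\epsilon=10^{-5}$. Cut $\gamma$ into three arcs of length at least $n/4$. Cut these further into $k$ pieces of length at most $\epsilon n$, with $k$ bounded. Choose $b_0$ in the projection of $\gamma$, and apply Lemma \ref{L:tree} at $b_0$ to the sections at the cut points.

Let $\mu$ be the median of the sections at the ends of the three arcs. The $i$th arc has a piece, from $p_i=(b_i,\sigma)$ to $(b_i',\sigma')$ say, with $\bar\mu\in[\bar\sigma,\bar\sigma']$. Put $\mu_i=m(\sigma,\sigma',\mu)$ and $y_i=(b_i,\mu_i)$. Then $\bar\mu_i=\bar\mu$, and $d(p_i,y_i)\le2\epsilon n$ by \eqref{E:mono}. Two of the $p_i$, say $p_1$ and $p_2$, are at least $n/4$ apart along $\gamma$. Hence $d(y_1,y_2)\ge n/75$.

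Let $\beta_i$ be a horizontal geodesic from $(b_0,\mu_i)$ to $y_i$. These have length at most $n/2$, and their initial points are within $2^k$. Assume $\beta_1$ is at least as long as $\beta_2$. Let $w\in\beta_1$ be at distance $\lfloor n/400\rfloor$ from $y_1$. If a point of $\beta_2$ is at distance $e$ from $w$, then it is within $n/400+e+2^k$ of $y_2$. So $n/75\le n/200+2e+2^k$, and $e\ge n/300$.

Each of the two arcs of $\gamma$ between $p_1$ and $p_2$, together with $\beta_2$ and three short connecting paths, joins the ends of $\beta_1$ by a path of length at most $2n$. By Lemma \ref{L:morse} this path comes within $\epsilon n$ of $w$. Only its part in $\gamma$ can do so. We obtain a point on each arc, and these two points are within $36\epsilon n$ along $\gamma$. The short way between them passes through $p_1$ or $p_2$. So $w$ is within $39\epsilon n$ of $y_1$ or $y_2$, a contradiction. The first criterion of Section 1.2.1 finishes the proof.
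\end{proof}

\section{Universal Cannon--Thurston maps.}

\subsection{Half-spaces and existence.}

Fix a flaring system and a base vertex $o=(b_0,\sigma_0)$, and put $\Phi(g)=go$ for $g\in\Gamma$. For $U\subset\partial\Gamma$ let
\[\Hs(U)=\{(b,\sigma): U\text{ wins for }\sigma\}.\]
Retracting a geodesic from $(b,\sigma)$ to $(b',\tau)$ gives a geodesic all of whose sections lie in $[\sigma,\tau]$. So any two points of $\Hs(U)$ are joined by a geodesic in $\Hs(U)$.

Let $\A$ be the set of $x\in\partial\Gamma$ such that $d(o,\Hs(U))\to\infty$ as the neighborhood $U$ shrinks to $x$. Equivalently, $(b_0,\sigma_n)$ leaves every bounded set whenever $\sigma_n\to x$.

Let $\Ns(U,V)$ be the set of vertices $b$ such that $\sigma\sim_b\tau$ for some $\sigma,\tau$ with $U$ winning for $\sigma$ and $V$ winning for $\tau$. Note that $\Ns(hU,hV)=\Ns(U,V)$ for $h\in\Gamma$. Distinct points $x,y$ form an \emph{ending pair} if there is $\xi\in\partial B$ at which $\Ns(U,V)$ accumulates for all neighborhoods $U$ of $x$ and $V$ of $y$.

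\begin{theorem}\label{T:general}
Suppose that both points of every ending pair lie in $\A$, and that some two distinct points of $\A$ do not form an ending pair. Then the following hold.
\begin{enumerate}
\item $\Phi$ extends continuously to $\Gamma\cup\A$, and its restriction $\partial\Phi:\A\to\partial X$ is $E$--equivariant.
\item Let $\sigma_n\to x$, and let $b_n$ be any vertices. Then $(b_n,\sigma_n)$ converges to a point of $\partial X$ if and only if $x\in\A$, and the limit is then $\partial\Phi(x)$. In particular $\Phi$ does not extend to any other point.
\item Distinct points of $\A$ have the same image if and only if they form an ending pair.
\item Let $x\in\A$ and $y\in\partial\Gamma$. If $d(\Hs(U),\Hs(V))$ is bounded over all neighborhoods $U$ of $x$ and $V$ of $y$, then $y\in\A$ and $\partial\Phi(y)=\partial\Phi(x)$.
\item $\partial\Phi$ is closed and surjective.
\end{enumerate}
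\end{theorem}

We begin with (1) and the ``if'' part of (2). Let $x\in\A$. By the convexity just noted, Gromov products at $o$ of points of $\Hs(U)$ tend uniformly to infinity as $U$ shrinks to $x$. So all sequences $(b_n,\sigma_n)$ with $\sigma_n\to x$ converge to one point, which we call $\partial\Phi(x)$.

If $g_n\to x$ in $\Gamma\cup\partial\Gamma$, then along a subsequence $g_n$ converges to the constant map $x$ away from a single point. Single points lose, so $g_n\sigma_0\to x$. If $x'\in\A$ is interior to $U$, then $\partial\Phi(x')$ is in the closure of $\Hs(U)$. This proves continuity. Equivariance follows from $e\Hs(U)=\Hs(eU)$.

We record what it means to lie outside $\A$.

\begin{lemma}\label{L:outside}
If $x\notin\A$, then there are a neighborhood $U_0$ of $x$ and a bounded set in $B$ that meets $\Ns(\partial\Gamma-U_0,U)$ for every neighborhood $U$ of $x$.
\end{lemma}
\begin{proof}
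Take $\theta_n\to x$ with $(b_0,\theta_n)$ bounded. Then $\sigma_0$ is joined to $\theta_n$ by a chain $\lambda_n^0,\dots,\lambda_n^k$ over a bounded set, with $k$ fixed. Pass to a subsequence so that each sequence $(\lambda_n^i)_n$ is uniformly spread or convergent. Let $i$ be least with $\lambda^i_n\to x$. A small neighborhood $U_0$ of $x$ loses for $\lambda_n^{i-1}$ for all large $n$.
\end{proof}

\subsection{Separation.}

\begin{lemma}\label{L:cross}
Suppose $\sigma_n\to x$ and $\tau_n\to y\ne x$. Let $U$ be a closed neighborhood of $x$ missing $y$, and let $b_n,b_n'$ be any vertices. For large $n$, some geodesic from $(b_n,\sigma_n)$ to $(b_n',\tau_n)$ passes within $1$ of a vertex $(c_n,\rho_n)$, where $\rho_n\in[\sigma_n,\tau_n]$, the set $U$ wins for $\rho_n$, and the $\rho_n$ are uniformly spread.
\end{lemma}
\begin{proof}
Take a geodesic whose sections lie in $[\sigma_n,\tau_n]$. It has a vertical edge $(\lambda,\lambda')$, over $c_n$ say, with $U$ winning for $\lambda$ and losing for $\lambda'$. Fix a section $\rho$ for which $U$ wins, and put $\rho_n=m(\lambda,\lambda',\rho)$. Then $U$ wins for $\rho_n$, and $\lambda\sim_{c_n}\rho_n$ by (S1).

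A set winning for $\rho_n$ wins either for $\rho$ or for both $\lambda$ and $\lambda'$. In the second case it meets both $U$ and its complement. It also wins for $\sigma_n$ or $\tau_n$, so it comes close to $x$ or to $y$. In all cases its diameter is bounded below.
\end{proof}

\begin{lemma}\label{L:horizontal}
Suppose $(b_0,\rho_n)$ is bounded and $(c_n,\rho_n)$ converges to a point of $\partial X$. Then $c_n$ converges to a point of $\partial B$. Let $c(n,r)$ be the vertex of $[b_0,c_n]$ at distance $r$ from $b_0$. For each large $r$, we have $\rho_n\sim_{c(n,r)}\rho_m$ for all sufficiently large $n$ and $m$.
\end{lemma}
\begin{proof}
The geodesics $[b_0,c_n]\times\{\rho_n\}$ start in a bounded set and their ends converge. So there is $L$ such that, for each $r$ and all large $n,m$, two of them are within $L$ at time $0$ and at time $2r$. Projecting to $B$ shows that $c_n$ converges. We also get chains from $\rho_n$ to $\rho_m$, with at most $2L$ steps, over the $2L$--balls about $b_0$ and about $c(n,2r)$. Lemma \ref{L:flare} applies once $r\ge2L+s(2L)$.
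\end{proof}

We can now prove (3). If $x,y\in\A$ form an ending pair, then $\Hs(U)$ and $\Hs(V)$ are within distance $1$ for all neighborhoods $U,V$. So $\partial\Phi(x)=\partial\Phi(y)$.

Conversely, let distinct points $x,y\in\A$ have the same image $\zeta$. Take $\sigma_n\to x$ and $\tau_n\to y$, and disjoint closed neighborhoods $U$ and $V$ of $x$ and $y$. Lemma \ref{L:cross} gives sequences $(c_n,\rho_n)$ and $(c_n',\rho_n')$ converging to $\zeta$, with $U$ winning for $\rho_n$ and $V$ for $\rho_n'$. By (S3), $(b_0,\rho_n)$ and $(b_0,\rho_n')$ are bounded. Interlace the two sequences and apply Lemma \ref{L:horizontal}. It shows that $\Ns(U,V)$ accumulates at $\xi=\lim c_n$. Interlacing the sequences for two choices of $U,V$ shows that $\xi$ does not depend on the choice.

\subsection{Surjectivity.}

The next proposition completes the proof of (2).

\begin{proposition}
If $\sigma_n\to x$ and $z_n=(b_n,\sigma_n)$ converges to $\zeta\in\partial X$, then $x\in\A$.
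\end{proposition}
\begin{proof}
Suppose instead that there are $\theta_n\to x$ with $(b_0,\theta_n)$ bounded. Every point of $\partial\Gamma$ is a conical limit point. So there are $h_k\in\Gamma$ and distinct $a,a'$ such that $h_kx\to a'$, while $h_k\to a$ locally uniformly away from $x$. For each fixed section $\sigma$ we have $h_k\sigma\to a$. Choose $k(n)\ge n$ and then $j(n)\ge n$ so that, writing $g_n=h_{k(n)}$,
\[g_n\sigma_n\to a,\qquad g_n\sigma_0\to a,\qquad g_n\sigma_{j(n)}\to a',\qquad g_n\theta_{j(n)}\to a'.\]
Apply Lemma \ref{L:cross} twice and translate back by $g_n^{-1}$. We get vertices $(c_n,\rho_n)$ within $1$ of geodesics from $z_n$ to $z_{j(n)}$, and sections $\rho_n^*\in[\sigma_0,\theta_{j(n)}]$, such that $g_n\rho_n$ and $g_n\rho_n^*$ are uniformly spread.

Then $(c_n,\rho_n)\to\zeta$. The sequence $(b_0,\rho_n^*)$ is bounded by \eqref{E:mono}, so $(b_0,\rho_n)$ is bounded by (S3). Moreover $\rho_n\to x$. Indeed, $g_n$ shrinks the complement of any neighborhood of $x$ to a set too small to win for $g_n\rho_n$.

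Fix a large $r$, and then $n$ as in Lemma \ref{L:horizontal}. Let $V,V'$ be any neighborhoods of $a,a'$. For large $k$ the set $V$ wins for $h_k\rho_n$, and $h_kx$ is interior to $V'$. Then $V'$ wins for $h_k\rho_m$ for all large $m$. Hence $c(n,r)\in\Ns(V,V')$. Letting $r$ and $n$ grow, we see that $a,a'$ form an ending pair.

On the other hand, the single vertex $c=c(n,r)$ lies in every $\Ns(V,V')$. So there are $\alpha_i\to a$ and $\alpha_i'\to a'$ with $\alpha_i\sim_c\alpha_i'$. The sections $m(\alpha_i,\alpha_i',\sigma_0)$ are uniformly spread, and they are related to $\alpha_i$ at $c$. Thus $(c,\alpha_i)$ is bounded and $a\notin\A$. This contradicts the hypothesis of Theorem \ref{T:general}.
\end{proof}

Part (4) follows from (2). Its hypothesis gives a sequence $(b_n,\tau_n)$ with $\tau_n\to y$ that stays a bounded distance from a sequence converging to $\partial\Phi(x)$.

For (5), suppose $x_n\in\A$ and $\partial\Phi(x_n)\to\zeta$. Pass to a subsequence with $x_n\to x\in\partial\Gamma$. A diagonal argument gives $\sigma_n\to x$ with $(b_0,\sigma_n)\to\zeta$. By (2), $x\in\A$ and $\partial\Phi(x)=\zeta$. So $\partial\Phi$ is closed.

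Its image is therefore closed and $E$--invariant, and by (3) it has at least two points. Since $E$ acts coboundedly, every vertex $w$ of $X$ is uniformly close to a uniform quasigeodesic with both ends in the image. One of these ends has Gromov product with $w$, based at $o$, at least $d(o,w)-O(1)$. So the image is dense in $\partial X$, and hence equal to it. This proves Theorem \ref{T:general}.\qed

\section{Closed surfaces.}

Here $\Gamma=\pi_1(S)$, $E=\Mod(S,z)$, and $B$ is the one-skeleton of $\C(S)$.

\subsection{The flaring system.}

Let $w$ be a multicurve. Subdivide the edges of $T_w$ at their midpoints. Each half-edge divides $\partial\HH$ into an open arc, on the side of the original vertex, and a closed arc. A section $\sigma$ orients every half-edge toward its winning arc. These orientations are consistent. They cannot lead to an end of the tree, since $\sigma$ is spread. So they lead to a single point $\sigma(w)$. The map $\sigma\mapsto\sigma(w)$ preserves medians and commutes with collapses. Every vertex of $T_w$ is in its image, as one sees by taking three generic points in the limit set of the corresponding region.

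Let $X_0$ be the graph built like a total graph from the relations $d_{T_v}(\sigma(v),\tau(v))\le1$. Retractions are $1$--Lipschitz on $X_0$. By the description of $\C(S,z)$ in Section 1.2.2, the map $(v,\sigma)\mapsto\sigma(v)$ is an equivariant quasi-isometry $X_0\to\C(S,z)$. So $X_0$ is hyperbolic and $E$ acts on it acylindrically. Write $d_v(\sigma,\tau)$ for the distance in $X_0$ from $(v,\sigma)$ to $(v,\tau)$.

Say that a closed half-plane of $\HH$ wins if its ideal arc wins. A \emph{center} of $\sigma$ is a point within $1$ of every winning half-plane. Centers exist by Helly's theorem in the Klein model. Indeed, any three winning half-planes share an ideal point or contain the three sides of an ideal triangle, so their $1$--neighborhoods meet. Also, finitely many winning half-planes have no common ideal point, which gives compactness. Every point of $\HH$ is a center of some $\langle x,y,w\rangle$, and uniformly spread sections have their centers in a bounded set.

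Call $(\sigma,\tau)$ \emph{short} if every half-plane winning for $\sigma$ is at distance less than $10$ from every half-plane winning for $\tau$. Fix a finite set $\mathcal V$ of representatives for the orbits of curves. Call $(\sigma,\tau)$ \emph{short at} $v$ if $(\phi\sigma,\phi\tau)$ is short for some $\phi\in E$ with $\phi v\in\mathcal V$. Distinct lifts of a curve in $\mathcal V$ are a definite distance apart, so this implies a uniform bound on $d_v(\sigma,\tau)$.

Choose $D$ larger than this bound, and large enough for the following consequence of the hyperbolicity of $X_0$. If $d_{v'}(\sigma,\tau)$ and $d_{v''}(\sigma,\tau)$ are at most $L$, if $(v'\cdot v'')_v\le2\delta$, and if $v$ is far enough from $v'$ and $v''$ in terms of $L$, then $d_v(\sigma,\tau)\le D$. By acylindricity, choose $R_1$ and $K$ so that, given two points of $X_0$ at distance at least $R_1$, at most $K$ elements move both by at most $2D+1$. Define $\sigma\sim_v\tau$ if
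\begin{enumerate}
\item[(i)] $(\sigma,\tau)$ is short at $v$, or
\item[(ii)] $d_v(\sigma,\tau)\le D$ and $d_{v'}(\sigma,\tau)\le D$ for some $v'$ with $d(v,v')\ge R_1$.
\end{enumerate}
In both cases $d_v(\sigma,\tau)\le D$. So the identity on vertices is a Lipschitz map from the total graph $X$ to $X_0$.

\begin{proposition}
These relations form a flaring system.
\end{proposition}
\begin{proof}
If disjoint sets win for $m(\alpha,\beta,\sigma)$ and $m(\alpha,\beta,\tau)$ respectively, then they win for $\sigma$ and $\tau$ respectively. So retractions preserve (i). They also preserve (ii), and (S1) holds.

For (S2) it is enough to show that one of the two sides is short. If not, there are half-planes $P,P'$ at distance at least $10$ winning for $\sigma_1,\sigma_4$ and for $\sigma_2,\sigma_3$ respectively. There are also half-planes $Q,Q'$ at distance at least $10$ winning for $\sigma_1,\sigma_2$ and for $\sigma_3,\sigma_4$. The ideal arc of $Q$ meets those of $P$ and $P'$. So $Q$ contains a geodesic passing within $1$ of the midpoint of the common perpendicular of $P$ and $P'$. The same holds for $Q'$, a contradiction.

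Sections with centers within $1$ of each other form a short pair, and (S3) follows. In the situation of (S4), $d_{v'}$ and $d_{v''}$ are at most $2D$. If $R$ is large, then $d_v\le D$, and also $d_u\le D$ for a vertex $u\in[v',v'']$ at least $R_1$ from $v$. So (ii) holds.
\end{proof}

\subsection{The domain.}

Say that $h\in\Gamma$ \emph{links} a pair of disjoint closed arcs $V,U$ if $hV$ and $hU$ lie in different components of $\partial\HH-(V\cup U)$.

\begin{lemma}\label{L:link}
There is $K'$ such that $\Ns(V,U)=\emptyset$ whenever more than $K'$ elements link $V,U$.
\end{lemma}
\begin{proof}
Suppose $\sigma\sim_v\tau$, with $V$ winning for $\sigma$ and $U$ for $\tau$. Let $h$ link $V,U$.

In case (i), we may apply an element of $E$ and assume that the half-planes over $V$ and $U$ have a common perpendicular $\kappa$ of length less than $10$. The segment $h\kappa$ lies in the strip between these half-planes and has its ends on opposite sides of $\kappa$. So $h\kappa$ meets $\kappa$, and the number of such $h$ is uniformly bounded.

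In case (ii), let $u$ be $v$ or $v'$. An arc that wins for both $\sigma$ and $\tau$ meets $V$ and $U$, so it contains $hV$ or $hU$. Its complement therefore cannot win for both $h\sigma$ and $h\tau$. Hence the segments $[\sigma(u),\tau(u)]$ and $[h\sigma(u),h\tau(u)]$ meet in $T_u$. The sections $\rho=m(\sigma,\tau,h\sigma)$ and $m(h\sigma,h\tau,\rho)$ then give the same point of $T_u$. By \eqref{E:mono}, which also holds in $X_0$, we get $d_u(\sigma,h\sigma)\le2D+1$. So there are at most $K$ such $h$.
\end{proof}

\begin{lemma}\label{L:inA}
The set $\A$ contains $\A(S)$.
\end{lemma}
\begin{proof}
First let $x\in\Afill$; this covers the endpoints of leaves of ending laminations. If $\sigma_n\to x$, then the centers of $\sigma_n$ converge to $x$. So $(b_0,\sigma_n)$ is a bounded distance from $\Phi(g_n)$ for some $g_n\to x$. By \cite{LMS}, the image of this sequence in $\C(S,z)$ leaves every bounded set. Hence $x\in\A$.

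Now suppose $x$ is not an endpoint of a simple geodesic, and let $r$ be a ray to $x$. Let $\Lambda$ be the closed invariant set of lines that are limits of translates of segments going out to infinity in $r$. We claim that $\Lambda$ contains arbitrarily small lines with endpoints on either side of $x$.

If two lines of $\Lambda$ cross, then translates of one of them cross $r$ at a definite angle arbitrarily far out, which proves the claim. Otherwise $\Lambda$ is a lifted geodesic lamination, and none of its leaves ends at $x$. If leaves cross $r$ arbitrarily far out, they must shrink to $x$, and the claim holds. If not, a tail of $r$ lies in a complementary region, and its distance to $\Lambda$ tends to zero. The completed region covers a finite-area surface with geodesic boundary, in which such a ray spirals onto a boundary curve or goes out a spike. So $r$ is asymptotic to a leaf, which is impossible.

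Let $V$ be any closed arc missing $x$. Choose $\ell\in\Lambda$ with endpoints outside $V$ and on either side of $x$. By the definition of $\Lambda$, there are infinitely many $h\in\Gamma$ with $hV$ close to one end of $\ell$ and $hx$ close to the other. Any $K'+1$ of them link $V,U$ once $U$ is a small enough arc about $x$. Lemmas \ref{L:link} and \ref{L:outside} give $x\in\A$.
\end{proof}

\begin{lemma}\label{L:paired}
The two points of an ending pair are paired.
\end{lemma}
\begin{proof}
Let $x,y$ be an ending pair, with associated point $\lambda\in\partial\C(S)$. It is enough to show that no lifted leaf of $\lambda$ crosses the geodesic from $x$ to $y$. If one does, then infinitely many do, with pairwise distinct endpoints. So there are nested arcs $U_0\subset\dots\subset U_{D+1}$, containing a neighborhood $U$ of $x$ and missing a neighborhood $V$ of $y$, with three leaves strictly separating $U_i$ from the complement of $U_{i+1}$ for each $i$.

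Take $v\in\Ns(U,V)$ close to $\lambda$. Then every curve $u$ within $D$ of $v$ has lifts close to all these leaves. Let $\sigma\sim_v\tau$, with $U$ winning for $\sigma$ and $V$ for $\tau$. Since $d_v(\sigma,\tau)\le D$, the two sections are joined by at most $D$ steps, each of length at most $1$ in $T_u$ for some such $u$. All the $U_i$ win for $\sigma$ and lose for $\tau$. So two consecutive $U_i$ separate the ends of one step. That step then crosses three edges of its tree, a contradiction.
\end{proof}

\begin{lemma}\label{L:twist}
Let $x,y$ be the ends of a lifted leaf of a minimal lamination. Then $d(\Hs(U),\Hs(V))$ is bounded over all neighborhoods $U$ of $x$ and $V$ of $y$.
\end{lemma}
\begin{proof}
The leaf is a limit of lifts of simple closed geodesics. Choose such a lift, of a curve $v$, with ends $p$ and $p'$ interior to $U$ and $V$. Let $a$ generate its stabilizer. The lift bounds two complementary regions of the preimage of $v$. Choose $q\in U$ in the limit set of the first region and $q'\in V$ in that of the second, both different from $p$ and $p'$. Put $\sigma=\langle p,p',q\rangle$ and $\tau=\langle p,p',q'\rangle$. Then $U$ wins for $\sigma$ and $V$ wins for $\tau$.

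A lift of a Dehn twist about $v$ fixes the first limit set pointwise and acts as $a^{\pm1}$ on the second. So the distance from $(v,\sigma)$ to $(v,a^j\tau)$ does not depend on $j$. To bound it we may assume that $v\in\mathcal V$. Both $\sigma$ and $\tau$ have centers within $1$ of the axis of $a$. For a suitable $j$, the centers of $\sigma$ and $a^j\tau$ are then a bounded distance apart.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:surface}.]
By Lemmas \ref{L:inA} and \ref{L:paired}, the points of an ending pair lie in $\A$. The ends of a lift of a non-simple closed geodesic lie in $\A$ and are not paired. So Theorems \ref{T:hyp} and \ref{T:general} apply. Points with the same image are paired, by Lemma \ref{L:paired}. Conversely, Lemma \ref{L:twist} shows that the ends of any leaf of an ending lamination have the same image. Hence so do all the vertices of a complementary polygon.

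Let $x\in Z$. A simple ray is asymptotic to a leaf of a minimal lamination, so $x$ is an end of such a leaf $(x,y)$. If $x$ were in $\A$, then Lemma \ref{L:twist} and Theorem \ref{T:general}(4) would give $\partial\Phi(x)=\partial\Phi(y)$. Then $x$ and $y$ would be paired, contrary to $x\in Z$. Thus $\A=\A(S)$.

Finally, let $\A'\supset\A(S)$ contain a point $x\in Z$, and take $(x,y)$ as above. Ending laminations are dense among measured laminations, and the support of a limit lies in every Hausdorff limit of the supports. So $(x,y)$ is a limit of leaves $(x_n,y_n)$ of lifted ending laminations. In the quotient of $\A'$, the classes $[x_n]=[y_n]$ converge to $[x]$. If $y\in\A'$, they also converge to $[y]\ne[x]$, and the quotient is not Hausdorff. If $y\notin\A'$, then $\{y_n\}$ is closed in $\A'$ and its image is not closed.
\end{proof}

\section{Free groups.}

Now $\Gamma=F$ and $E=\Aut(F)$.

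\subsection{Sections along folding paths.}

A natural edge of a free splitting divides $\partial F$ into two nonempty clopen \emph{sides}; we call this partition its \emph{wall}. A section $\sigma$ orients the edges of $\widetilde G$ toward a unique vertex $\sigma(G)$. Collapsing gives a vertex $\sigma(T)$ in every free splitting $T$. These maps preserve medians and are onto the natural vertices. Let $d_T(\sigma,\tau)$ be the number of walls of $T$ separating $\sigma$ from $\tau$. Let $d_G(\sigma,\tau)$ be the metric length of $[\sigma(G),\tau(G)]$.

For an oriented segment $J\subset\widetilde G$, let $J^-$ and $J^+$ be the sets of initial and terminal ends of lines through $J$. Then $J$ sees a wall exactly when one side contains $J^-$ and the other contains $J^+$. If $J\subset[\sigma(G),\tau(G)]$, then every wall seen by $J$ separates $\sigma$ from $\tau$.

Suppose $J_1,K,J_2$ are successive subsegments of a segment, and $K$ has a branch point in its interior. Suppose each $J_i$ sees a wall, and let $P_i$ be its side containing $J_i^-$. Then
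\begin{equation}\label{E:nest}
P_1\subset K^-,\qquad\partial F-P_2\subset K^+,\qquad\text{and so}\quad P_1\subsetneq P_2 .
\end{equation}
In particular the two walls are different.

Part (1) of the next lemma is a form of the unfolding principle of \cite{BF14}.

\begin{lemma}\label{L:persist}
Let $G_t$ be a folding path, let $s<t<u$, and let $J$ be a segment of $\widetilde G_t$.
\begin{enumerate}
\item If $J$ has an illegal turn in its interior, it sees a wall of $G_s$.
\item If $J$ is legal of length $3$, it sees edges of $\widetilde G_u$ of total length at least $e^{u-t}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), use the notation of (O1). Choose distinct points $y_1,y_2\in J$, on either side of the turn, with the same image $p$ in the final tree. Consider the preimage under $f$ of the closed $h$--ball about $p$. By (O1), the preimage of $y_i$ in $\widetilde G_s$ lies in a single component $K_i$ of this set, and $K_1\ne K_2$. A line through $J$, realized in $\widetilde G_s$, maps over $y_1$ and $y_2$. So it meets the disjoint closed subtrees $K_1$ and $K_2$, and it contains the bridge between them.

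For (2), the map $\widetilde G_t\to\widetilde G_u$ embeds $J$ and scales lengths by $e^{u-t}$. By (O6) its backtracking is at most $e^{u-t}$. So every line through $J$ contains the image of the middle third of $J$.
\end{proof}

\begin{proposition}\label{P:between}
For each $D$ there are $C$ and $K$ with the following property. Let $s<t<u$ be times on a folding path, with $d_\FF(G_s,G_t)\ge C$ and $d_\FF(G_t,G_u)\ge C$. Let $T'$ and $T''$ be within $D$ of $G_s$ and $G_u$ in $\FS$. Then for all sections $\sigma,\tau$,
\[d_{G_t}(\sigma,\tau)\le K\big(d_{T'}(\sigma,\tau)+d_{T''}(\sigma,\tau)+1\big).\]
\end{proposition}
\begin{proof}
A \emph{block} is a segment of $\widetilde G_t$ of length $I$. It is \emph{negative} if it is illegal, and \emph{positive} otherwise. Define $k_0=1$ and $k_{j+1}=6N(k_j+1)$. We claim that, for $j\le D$, a segment $J$ containing $k_j$ non-overlapping negative blocks sees a wall of every splitting within $j$ of $G_s$ in $\FS$. For $j=0$ this is Lemma \ref{L:persist}(1).

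Assume the claim for $j$. Let $T$ be within $j$ of $G_s$, let $T_1$ be adjacent to $T$, and let $J$ contain $k_{j+1}$ negative blocks. If $T_1$ collapses to $T$, then every wall of $T$ is a wall of $T_1$, and we are done. So suppose that $T$ collapses to $T_1$, and that $J$ sees no wall of $T_1$.

The segment $J$ contains subsegments $J_1,\dots,J_{6N}$, separated by negative blocks, each of which sees an oriented natural edge $e_i$ of $T$. Two of these edges lie in the same orbit, say $ge_i=e_{i'}$ with $i<i'$. Let $J_0$ be a negative block between $J_i$ and $J_{i'}$. By \eqref{E:nest}, the negative sides satisfy $P_i\subsetneq P_{i'}=gP_i$. So $g\ne1$, its repelling fixed point lies in $P_i\subset J_0^-$, and its attracting fixed point lies in $\partial F-P_{i'}\subset J_0^+$. Thus the axis of $g$ in $\widetilde G_t$ contains $J_0$.

Every edge of $T$ from $e_i$ to $e_{i'}$, inclusive, is seen by $J$. All these edges are therefore collapsed in $T_1$. So $g$ lies in a vertex group $A$ of $T_1$. This is a proper free factor whose distance from $G_s$ in $\FF$ is bounded in terms of $D$, and its minimal subtree in $\widetilde G_t$ contains $J_0$. For large $C$ this contradicts (O3), and the claim is proved.

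The same argument works for positive blocks and $G_u$, using Lemma \ref{L:persist}(2) and the other half of (O3).

Now cut $[\sigma(G_t),\tau(G_t)]$ into blocks and a shorter remainder. By the claim and \eqref{E:nest}, there are fewer than $(k_D+1)(d_{T'}(\sigma,\tau)+1)$ negative blocks. The positive blocks are bounded in the same way using $T''$.
\end{proof}

\subsection{The flaring system.}

We first choose some constants. Let $n_0=(6N)^2$, which bounds the number of oriented turns at the natural vertices of a graph in Outer space. Put $M=9N(n_0+1)$.

By (O2) there is $D_0\ge2$ as follows. Given two folding paths, join their initial points by a geodesic of $\FS$, and likewise their terminal points. Then each point of the first path is within $D_0$ of the second path or of one of these geodesics. Let $C$ and $K$ be given by Proposition \ref{P:between} for $D=D_0+1$, and put
\[L_1=K(2M+1),\qquad L=4K(6NL_1+1).\]

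We form $B$ by adding edges to $\CS$. Whenever some $g\ne1$ has length at most $L$ throughout a folding path, we join all pairs of vertices in the projection of that path. By (O2) and the second criterion of Section 1.2.1, $B$ is hyperbolic. Moreover, geodesics of $\CS$, $\FF$ and $\FS$, as well as folding paths, project uniformly Hausdorff close to geodesics of $B$.

So there is $D_1$ with the following property. Suppose $(b'\cdot b'')_b\le2\delta$, and a folding path has its ends within $D$ of $b'$ and $b''$. If $b$ is far enough from $b'$ and $b''$ in terms of $D$, then the path contains a graph all of whose one-edge collapses are within $D_1$ of $b$. We also take $D_1$ so large that a one-edge splitting is within $D_1$ of each primitive class elliptic in it. Define
\[\sigma\sim_b\tau\iff d_T(\sigma,\tau)\le M\text{ for some one-edge splitting $T$ within $D_1$ of $b$ in $B$.}\]

\begin{proposition}
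These relations form a flaring system.
\end{proposition}
\begin{proof}
The map $\sigma\mapsto\sigma(T)$ is a median-preserving map to a tree, which gives (S1) and (S2). For (S3), take the Cayley tree of a basis containing a representative of $b$. Sections giving equal or adjacent vertices of this tree are related at $b$, and uniformly spread sections give a bounded set of vertices.

We prove (S4). Choose a large constant $C'$, and then a much larger $R$. By Lemma \ref{L:refine}, $\sigma$ and $\tau$ are joined by at most four steps $(\sigma_j,\tau_j)$. The $j$th step has length at most $M$ in splittings $T_j'$ and $T_j''$ within $D_1$ of $b'$ and $b''$. By (O1) there is a folding path $G^j$ whose ends are within $2$ of $T_j'$ and $T_j''$ in $\FS$.

Write $G_t=G^1_t$, and let $t_0$ be a time at which all one-edge collapses are within $D_1$ of $b$. Choose $s<s'<t_0<u'<u$ as follows. The graphs $G_{s'}$ and $G_{u'}$ are, up to a bounded error, at distance $C'$ from $G_{t_0}$ in $B$, and the path between them stays within $C'$ of $G_{t_0}$. The graphs $G_s$ and $G_u$ are, up to a bounded error, at distance $3C'$ from $G_{t_0}$.

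\medskip\noindent\textbf{Claim.} $d_{G_t}(\sigma,\tau)\le L$ for all $t\in[s',u']$.

\medskip
The geodesics of $\FS$ joining the ends of $G^1$ to those of $G^j$ project near $b'$ and $b''$. So $G_s$ is within $D_0$ in $\FS$ of a graph $G$ on $G^j$. This graph is far from both ends of $G^j$ in $B$, and hence in $\FF$. Proposition \ref{P:between}, applied to $G^j$, gives $d_G(\sigma_j,\tau_j)\le L_1$. Collapse all but the longest edge of $G$. We obtain a splitting within $D_0+1$ of $G_s$ in which $(\sigma_j,\tau_j)$ has length at most $3NL_1$. In the same way we obtain one near $G_u$. Now apply Proposition \ref{P:between} to $G^1$. It gives $d_{G_t}(\sigma_j,\tau_j)\le L/4$ for $t\in[s',u']$. Summing over $j$ proves the claim.

\medskip
Let $J=[\sigma(G_{t_0}),\tau(G_{t_0})]$. Since the projection from Outer space is coarsely Lipschitz, $e^{u'-t_0}>L$ when $C'$ is large. By the claim and Lemma \ref{L:persist}(2), $J$ contains no legal segment of length $3$.

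Suppose $J$ has two illegal turns $\theta$ and $g\theta$ in the same oriented orbit, with $g\neq1$. For each $t\in[s',t_0)$, a short segment about $\theta$ sees an edge $e$ of $\widetilde G_t$, and its translate about $g\theta$ sees $ge$. Both edges lie in $[\sigma(G_t),\tau(G_t)]$, so $g$ has length at most $L$ in $G_t$. By continuity this also holds at $t_0$. Then $G_{s'}$ and $G_{t_0}$ are within $1$ of each other in $B$, contrary to the choice of $s'$.

So $J$ has at most $n_0$ illegal turns, and its length is at most $3(n_0+1)$. Collapsing all but the longest edge of $G_{t_0}$ gives a splitting $T$ within $D_1$ of $b$ with $d_T(\sigma,\tau)\le M$.
\end{proof}

The next lemma shows that the added edges have not destroyed any boundary points. Its second half uses the argument of Kobayashi and Luo; see \cite{MM}.

\begin{lemma}\label{L:base}
Let one-edge splittings $T_n$ converge projectively to $T$.
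\begin{enumerate}
\item If $T_n$ converges to a point of $\partial B$, then $T$ is free arational.
\item If $T$ is free arational, then $T_n$ is unbounded in $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
Geodesics of $\CS$ are close to geodesics in $B$. So Gromov products in $B$ are coarsely bounded by those in $\CS$, and (1) follows from (O4).

For (2), let $\xi\in\partial\CS$ correspond to $T$. We claim that if $a_n\to\xi$ in $\CS$, and $a_n'$ is adjacent to $a_n$ in $B$, then $a_n'\to\xi$ in $\CS$. Only the new edges need an argument. For these, $a_n$ and $a_n'$ are projections of graphs $G_n$ and $G_n'$ in which some $g_n\ne1$ has length at most $L$.

Let $\lambda_n,\lambda_n'\ge1$ be the Lipschitz constants from a fixed graph to $G_n$ and $G_n'$. Then $\lambda_n\to\infty$. Pass to a subsequence so that $G_n/\lambda_n\to T_1$ and $G_n'/\lambda_n'\to T_2$, and so that the currents $g_n/|g_n|$ converge to $\mu\ne0$; here $|g_n|$ is cyclic word length. By (O4), $T_1$ is free arational and represents $\xi$. Since $\ell_{G_n}(g_n)/\lambda_n\to0$ and $T_1$ is free, $|g_n|\to\infty$. So $\langle T_1,\mu\rangle=\langle T_2,\mu\rangle=0$. By (O5), $T_2$ also represents $\xi$, and the claim follows from (O4).

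If $T_n$ were bounded in $B$, finitely many applications of the claim would show that a constant sequence converges to $\xi$.
\end{proof}

\subsection{Filling points and dual laminations.}

\begin{lemma}\label{L:filling}
$\A=\A(F)$.
\end{lemma}
\begin{proof}
Let $x\notin\A$. By Lemma \ref{L:outside}, there are a ray to $x$ and splittings $T_n$, bounded in $B$, such that the initial segment of length $n$ sees at most $M$ walls of $T_n$. Suppose some initial segment sees a wall of $T_n$ for infinitely many $n$. Pass to this subsequence, and delete that segment and two more edges from the ray. By \eqref{E:nest} this lowers the bound $M$ by one. After at most $M$ such steps, each initial segment sees no wall of $T_n$ for all large $n$. A subsequence of $T_n$ converges, and by Lemma \ref{L:base}(2) its limit is not free arational. So $x$ is non-filling.

Conversely, let $x$ be non-filling, with initial segments $J_n$ and splittings $T_n$. Put $V=J_1^-$ and $U_n=J_n^+$. The sections for which $V$ wins give a convex set of vertices of $T_n$, and so do those for which $U_n$ wins. If these two sets were disjoint, an edge would separate them. Since every nonempty open set wins for some section, one side of its wall would contain $V$ and the other would contain $U_n$. Then $J_n$ would see this edge.

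So there are $\sigma_n$ and $\tau_n$, with $V$ winning for $\sigma_n$ and $U_n$ for $\tau_n$, that give the same vertex of $T_n$. The sections $\rho_n=m(\sigma_n,\tau_n,\sigma_0)$ also give this vertex, and they are uniformly spread. Let $b_n$ be a primitive class elliptic in $T_n$. If $x\in\A$, then $(b_n,\tau_n)$ converges to $\partial\Phi(x)$, and hence so does the adjacent vertex $(b_n,\rho_n)$. By Lemma \ref{L:horizontal}, $b_n$ converges to a point of $\partial B$. This contradicts Lemma \ref{L:base}(1).
\end{proof}

Give one-edge splittings edges of length one. A sequence of them has a subsequence with $T_n/\lambda_n\to T$ for some $\lambda_n\ge1$ and some nontrivial very small tree $T$.

Let $J$ be a segment in the Cayley tree of any basis, labeled by a word $w$. Add at most one letter to $w$ to get a cyclically reduced word $g_J$. Suppose $J$ sees at most $M$ edges of $T_n$ for all large $n$. For $P\in T_n$, the bound on backtracking in (O6) shows that $J$ sees every edge of $[P,wP]$ that is more than $\sum_id(P,a_iP)$ from both ends. Hence $\ell_{T_n}(g_J)\le3V(T_n)+M+2$. In the limit,
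\begin{equation}\label{E:length}
\ell_T(g_J)\le3V(T)+\limsup_n\frac{M+2}{\lambda_n}.
\end{equation}

\begin{lemma}\label{L:leafends}
Let $T_*$ be free arational. If a ray to $x$ contains arbitrarily long segments of leaves of $L(T_*)$, then $x$ is filling.
\end{lemma}
\begin{proof}
Suppose that initial segments of length $n$ of some ray to $x$ see no edges of splittings $T_n$, and that $T_n/\lambda_n\to T$. This ray also contains leaf segments $J_k$ with lengths tending to infinity. By \eqref{E:length}, $\ell_T(g_{J_k})$ is bounded. Let $\mu$ be an accumulation point of the currents $g_{J_k}/|g_{J_k}|$. Then $\mu$ is supported in $L(T_*)$, and $\langle T,\mu\rangle=0$. By (O5), $T$ is free arational.
\end{proof}

\begin{lemma}\label{L:pairsfree}
Every ending pair is a leaf of $L(T)$ for some free arational tree $T$.
\end{lemma}
\begin{proof}
Let $x,y$ be an ending pair. Shrinking neighborhoods of $x$ and $y$, we find splittings $T_n$ converging to a point of $\partial B$ with the following property. In the Cayley tree of any basis, each compact segment $J$ of the line $(x,y)$ sees at most $M$ edges of $T_n$ for all large $n$.

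Pass to a subsequence with $T_n/\lambda_n\to T$. By Lemma \ref{L:base}(1), $T$ is free arational. It has arbitrarily small positive translation lengths, while those of $T_n$ are integers, so $\lambda_n\to\infty$. Given $\epsilon>0$, use (O6) to choose a basis with $V(T)<\epsilon$. By \eqref{E:length}, $\ell_T(g_J)<3\epsilon$ for every $J$. A conjugate of $g_J$ has its axis through $J$, and these axes converge to $(x,y)$ as $J$ grows. So $(x,y)\in L(T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:free}.]
By Lemmas \ref{L:filling} and \ref{L:leafends}, $\A=\A(F)$ contains the ends of all leaves dual to free arational trees. It also contains every infinite word in which all reduced words occur. By Lemma \ref{L:pairsfree}, the points of an ending pair lie in $\A$. A word in which all reduced words occur belongs to no ending pair, since the lamination of a free tree contains no periodic line. So Theorems \ref{T:hyp} and \ref{T:general} apply, and points with the same image form a leaf of the stated kind.

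It remains to show that the two ends of every leaf of $L(T)$ have the same image, for $T$ free arational. By (O5) it is enough to treat a leaf $(x,y)$ of $L_0(T)$. By (O6) there are primitive elements $g_n$ with $\ell_T(g_n)\to0$. A limit of the currents $g_n/|g_n|$ is supported in $L(T)$, so its support contains $L_0(T)$. Hence, given open neighborhoods $U$ of $x$ and $V$ of $y$, some primitive element $g$ has one fixed point in each.

Let $A$ be a free factor of rank $N-1\ge2$ containing $g$, and let $T_A$ be the one-edge splitting with vertex group $A$. Choose three points in $\partial A\cap U$ and three in $\partial A\cap V$, and let $\sigma$ and $\tau$ be the corresponding sections. No wall of $T_A$ divides $\partial A$, so $d_{T_A}(\sigma,\tau)=0$. Thus $d(\Hs(U),\Hs(V))\le1$, and Theorem \ref{T:general}(4) gives $\partial\Phi(x)=\partial\Phi(y)$.
\end{proof}

\end{document}
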